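\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{defns}[theorem]{Definitions}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{notn}[theorem]{Notation}

\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\U}{\mathcal U}

\begin{document}
\title{Affine skew rational function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goodearl and Letzter have asked whether the quotient division ring of a skew polynomial ring $D[y;\tau,\delta]$ over a division algebra $D$ must fail to be finitely generated as an algebra over the base field. We show that the answer is negative over every countable field, both for derivations and for automorphisms. In each of these two cases we give a criterion for finite generation and construct examples that have three generators and contain a prescribed countable division algebra. They are the quotient rings of finitely generated simple principal ideal domains with a unique simple module.
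\end{abstract}

\maketitle

\section{Introduction}
An algebra over a field $k$ is \emph{affine} if it is finitely generated as a $k$-algebra. The standard example of a field that is finitely generated as a field but is not affine is the rational function field $k(y)$. The reason is Euclid's: there are infinitely many monic irreducible polynomials, and only finitely many of them divide the denominators of a finite set of fractions. This observation lies behind the weak Nullstellensatz.

The noncommutative counterpart of $k(y)$ is the quotient division ring $D(y;\tau,\delta)$ of a skew polynomial ring $D[y;\tau,\delta]$, where $D$ is a division algebra over $k$, $\tau$ is a $k$-automorphism of $D$ and $\delta$ is a $k$-linear $\tau$-derivation. When $k$ is uncountable, a theorem of Amitsur \cite{Am} shows that $D(y;\tau,\delta)$ is not affine. Countable fields were taken up by Goodearl and Letzter \cite{GL}, who adapted Euclid's argument with simple modules in place of irreducible polynomials. They proved that $D(y)$ is never affine when $y$ is central \cite[Corollary 2.4]{GL}, and that neither $D(y;\tau)$ nor $D(y;\delta)$ is affine when $k$ is infinite and $D\otimes_kD^{\rm op}$ is Noetherian \cite[Theorem 3.6]{GL}. Their applications include the Weyl skew fields and the quotient rings of quantum affine spaces. The paper ends with the question whether $D(y;\tau,\delta)$ must be non-affine for all $D$, $\tau$ and $\delta$.

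Here we answer this question. Suppose first that $\tau=\id_D$. Theorem~\ref{criterion} says that $D(y;\delta)$ is affine if and only if
\begin{enumerate}
\item $D$ is generated, as a $k$-algebra, by finitely many elements and their successive derivatives, and
\item $D[y;\delta]$ has only finitely many simple modules up to isomorphism.
\end{enumerate}
Each condition has a history. Resco and Small \cite{RS} used a field of infinite dimension over $k$ that satisfies (i) to build an affine Noetherian algebra that does not remain Noetherian when the base field is extended. Cozzens \cite{Coz} obtained simple principal ideal domains with a single simple module from fields in which all linear differential equations can be solved, and there are similar examples, involving automorphisms, in \cite{Coz} and \cite{Os}. The difficulty is to satisfy the two conditions together, because each solution that is adjoined for the sake of (ii) brings new elements to be generated in (i).

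Our main results, Theorems~\ref{mainder} and \ref{mainaut}, show that this can be done. If $k$ is countable, which here includes finite, then there are a division algebra $D$, a derivation $\delta$ of $D$ and an element $u\in D$ such that
\[
D[y;\delta]\text{ is generated by }u,y\quad\text{and}\quad D(y;\delta)\text{ is generated by }u,y,y^{-1}
\]
as $k$-algebras. The centre of $D(y;\delta)$ is $k$, and $(D,\delta)$ can be chosen to extend any given countable division algebra with a derivation. There is a parallel result for $D(y;\tau)$. Consequently the question of Goodearl and Letzter has a positive answer over $k$ precisely when $k$ is uncountable. The examples are, in particular, affine division algebras of infinite dimension over their centres, the existence of which is recorded as an open problem in \cite{GL}. They are not algebraic, so they have no bearing on the Kurosh problem.

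The constructions rest on Cohn's embedding of a tensor ring in a universal field of fractions \cite{Cfir}. Making a partially defined derivation or isomorphism inner in a larger division ring belongs to the same circle of ideas as his analogues of the Higman--Neumann--Neumann theorems \cite[Chapter 5]{Cskew}, although the generators obtained there generate only as a division ring. To control the extensions we use universal derivations, following Bergman and Dicks \cite{BD} and Schofield \cite{Sch}. They provide a notion of independence with two useful features. The values of a derivation on independent elements can be chosen at will and, by taking commutators, one independent element yields two. One of the two is used to reach a prescribed element of $D$ and the other is kept for the next step.

Independence is introduced in Section~\ref{prelims} and the criterion for affineness is proved in Section~\ref{affineness}. Sections~\ref{derivations} and \ref{automorphisms} contain the two constructions. In Section~\ref{examples} we look at some further examples and see, in particular, that with two or more commuting automorphisms the quotient division ring is never affine.

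\section{Preliminaries}\label{prelims}
\begin{defns}
All algebras are over a fixed field $k$, all homomorphisms and derivations are $k$-linear and $k$ acts centrally on all bimodules. Thus a bimodule over an algebra $W$ is a left module over $W\otimes_kW^{\rm op}$. We say that elements $m_1,\ldots,m_n$ of such a bimodule are \emph{free} if they are linearly independent over $W\otimes_kW^{\rm op}$. If $m$ is free and $a,b$ are units of $W$ then $amb$ is free.

Let $A\subseteq W$ be division algebras. The map
\[
d_A:W\rightarrow W\otimes_AW,\qquad d_A(w)=w\otimes1-1\otimes w,
\]
is a derivation that vanishes on $A$. Elements $l_1,\ldots,l_n$ of $W$ will be called \emph{independent over} $A$ if $d_A(l_1),\ldots,d_A(l_n)$ are free. We write $A(l_1,\ldots,l_n)$ for the division subalgebra generated by $A$ and the $l_i$, and $[a,b]$ for $ab-ba$.
\end{defns}

\begin{lemma}\label{test}
Let $A\subseteq W$ be division algebras, let $\Omega$ be the kernel of the multiplication map $W\otimes_AW\rightarrow W$ and let $\partial$ be a derivation from $W$ to a $W$-bimodule $M$ such that $\partial(A)=0$. There is a bimodule homomorphism $\Omega\rightarrow M$ sending $d_A(w)$ to $\partial(w)$ for all $w\in W$. In particular, if $\partial(l_1),\ldots,\partial(l_n)$ are free then $l_1,\ldots,l_n$ are independent over $A$.
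\end{lemma}
\begin{proof}
As $\partial(A)=0$, the rule $a\otimes b\mapsto\partial(a)b$ defines a homomorphism of right $W$-modules on $W\otimes_AW$. It sends $d_A(w)$ to $\partial(w)$. If $\sum a_ib_i=0$ then $\sum\partial(wa_i)b_i=w\sum\partial(a_i)b_i$, so its restriction to $\Omega$ is also left $W$-linear.
\end{proof}

\begin{lemma}\label{indep}
Let $A\subseteq W\subseteq W'$ be division algebras and let $l_1,\ldots,l_n\in W$, where $n\geq0$.
\begin{enumerate}
\item The $l_i$ are independent over $A$ in $W$ if and only if they are independent over $A$ in $W'$.
\item If the $l_i$ are independent over $A$ and $x_1,\ldots,x_m\in W'$ are independent over $W$ then $l_1,\ldots,l_n,x_1,\ldots,x_m$ are independent over $A$.
\item If $n\geq1$ and the $l_i$ are independent over $A$ then $l_n$ is independent over $A(l_1,\ldots,l_{n-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Independence in $W$ is the injectivity of the bimodule map $(W\otimes_kW)^n\rightarrow W\otimes_AW$ determined by the $d_A(l_i)$. The corresponding map for $W'$ is obtained by applying the exact and faithful functor $W'\otimes_W-\otimes_WW'$.

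(ii) Take a linear relation between the $d_A(l_i)$ and the $d_A(x_j)$ in $W'\otimes_AW'$. The natural map to $W'\otimes_WW'$ kills each $d_A(l_i)$ and sends $d_A(x_j)$ to $d_W(x_j)$, so the coefficients of the $d_A(x_j)$ are zero. The remaining coefficients are zero by (i).

(iii) Let $K=A(l_1,\ldots,l_{n-1})$ and let $L$ be the sub-bimodule of $W\otimes_AW$ generated by $d_A(l_1),\ldots,d_A(l_{n-1})$. The elements $w$ with $d_A(w)\in L$ form a division subalgebra of $W$, so $d_A(K)\subseteq L$. Since $d_A(K)$ generates the kernel of the natural surjection $W\otimes_AW\rightarrow W\otimes_KW$, that kernel is $L$. Hence the image $d_K(l_n)$ of $d_A(l_n)$ is free.
\end{proof}

The next lemma is the means by which one independent element is turned into two.

\begin{lemma}\label{double}
Let $A\subseteq W$ be division algebras and let $l\in W$ be independent over $A$.
\begin{enumerate}
\item If $u,v\in A$ are independent over $k$ then $[u,l]$ and $[v,l]$ are independent over $A$.
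\item If $a\in A$ and $[a,l]=0$ then $a\in k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bimodule map $W\otimes_kW\rightarrow W\otimes_AW$ given by $a\otimes b\mapsto a\,d_A(l)\,b$ is injective. For $a\in A$, it sends $d_k(a)$ to $d_A([a,l])$. This gives (i), by Lemma~\ref{indep}(i). In (ii) it gives $a\otimes1=1\otimes a$ in $W\otimes_kW$, whence $a\in k$.
\end{proof}

A \emph{fir} is a ring in which all left ideals and all right ideals are free of unique rank. An $n\times n$ matrix is \emph{full} if it is not the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. The following theorem is due to Cohn; see \cite[Sections 2.4, 2.6 and 7.5]{Cfir}.

\begin{theorem}\label{cohn}
Let $W$ be a division ring and let $N$ be a $W$-bimodule. The tensor ring $T_W(N)=W\oplus N\oplus(N\otimes_WN)\oplus\cdots$ is a fir. The ring obtained from it by universally inverting all full matrices is a division ring in which $T_W(N)$ embeds.
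\end{theorem}

\begin{notn}
When $W$ is a division algebra, the division ring in Theorem~\ref{cohn} will be denoted by $\U(W,N)$. It is generated as a division ring by $W$ and $N$, so it is a $k$-algebra and it is countable if $W$ and $N$ are countable.
\end{notn}

\begin{lemma}\label{partial}
Let $W'=\U(W,N)$. There is a derivation
\[
\partial:W'\rightarrow W'\otimes_WN\otimes_WW'
\]
such that $\partial(W)=0$ and $\partial(m)=1\otimes m\otimes1$ for all $m\in N$. In particular, if $N$ is a free bimodule with basis $x_1,\ldots,x_n$ then $x_1,\ldots,x_n$ are independent over $W$.
\end{lemma}
\begin{proof}
Let $M=W'\otimes_WN\otimes_WW'$ and make $W'\oplus M$ into a ring in which $M$ is an ideal of square zero. There is a homomorphism $T_W(N)\rightarrow W'\oplus M$ under which $w\mapsto(w,0)$ for $w\in W$ and $m\mapsto(m,1\otimes m\otimes1)$ for $m\in N$. The image of a full matrix is invertible modulo $M$ and is therefore invertible, so the homomorphism extends to $W'$. By the uniqueness of such extensions, its first component is $\id_{W'}$. Its second component is the required derivation. The last statement follows from Lemma~\ref{test}.
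\end{proof}

\section{Affineness of $D(y;\delta)$ and $D(y;\tau)$}\label{affineness}
In this section $D$ is a division algebra equipped with either a derivation $\delta$ or an automorphism $\tau$. In the first case we set $R=D[y;\delta]$, where $ya=ay+\delta(a)$, and $c=y$. In the second we set $R=D[y^{\pm1};\tau]$, where $ya=\tau(a)y$, and $c=y-1$. In both cases $R$ is a principal left and right ideal domain that is not a division ring, and $R/Rp$ is finite-dimensional over $D$ for all non-zero $p\in R$. The module $R/Rc$ is one-dimensional over $D$ and hence simple. It can be identified with $D$, with $c$ acting as $\delta$ or $\tau-\id_D$. We write $Q$ for the quotient division ring of $R$, that is, for $D(y;\delta)$ or $D(y;\tau)$.

\begin{defns}\label{closeddef}
A subalgebra $F$ of $D$ is \emph{stable} if $\delta(F)\subseteq F$ or $\tau(F)=F$, as appropriate. A subset of $D$ \emph{stably generates} $D$ if it lies in no proper stable subalgebra. Subalgebras here are not required to be closed under taking inverses.

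We say that $(D,\delta)$ is \emph{linearly closed} if, for all $n\geq1$, all $C\in M_n(D)$ and all rows $b\in D^n$, there is a non-zero row $x\in D^n$ such that
\begin{equation}\label{dereq}
\delta(x)=xC+b.
\end{equation}
Similarly $(D,\tau)$ is \emph{linearly closed} if, for all $n\geq1$, all $C\in GL_n(D)$ and all $b\in D^n$, there is a non-zero row $x\in D^n$ such that
\begin{equation}\label{auteq}
\tau(x)=xC+b.
\end{equation}
\end{defns}

\begin{lemma}\label{similar}
Let $p$ and $q$ be non-zero elements of $R$ such that $R/Rp\simeq R/Rq$. Then $p^{-1}=sq^{-1}r+t$ for some $r,s,t\in R$.
\end{lemma}
\begin{proof}
Let $a+Rp$ be the image of $1+Rq$ under an isomorphism. It is annihilated by $q$ and it generates $R/Rp$, so $qa=rp$ and $sa+tp=1$ for some $r,s,t\in R$. Therefore $p^{-1}=sap^{-1}+t=sq^{-1}r+t$.
\end{proof}

The necessity of the second condition in the following criterion is due to Goodearl and Letzter. They show in \cite[Corollary 2.3]{GL} that if a hereditary Noetherian prime algebra has infinitely many isomorphism classes of simple right modules then its quotient ring is not affine.

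\begin{theorem}\label{criterion}
The division algebra $Q$ is affine if and only if
\begin{enumerate}
\item $D$ is stably generated by a finite set;
\item there are only finitely many isomorphism classes of simple left $R$-modules.
\end{enumerate}
More precisely, if $X$ stably generates $D$ and every simple left module is isomorphic to one of $R/Rq_1,\ldots,R/Rq_m$, where each $q_i\neq0$, then $R$ is generated by $X$, $y$ and, in the automorphism case, $y^{-1}$, and $Q$ is generated by $R$ and $q_1^{-1},\ldots,q_m^{-1}$.
\end{theorem}
\begin{proof}
Let $X$ and $q_1,\ldots,q_m$ be as stated. The assertion about $R$ holds because $\delta(a)=[y,a]$ or $\tau^{\pm1}(a)=y^{\pm1}ay^{\mp1}$ for all $a\in D$. Every non-zero non-unit of $R$ is a product of elements $p$ for which $R/Rp$ is simple and, by Lemma~\ref{similar}, each such $p$ is invertible in the algebra generated by $R$ and the $q_i^{-1}$. That algebra is therefore $Q$. Thus (i) and (ii) imply that $Q$ is affine.

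Conversely, suppose that $Q$ is affine. Then (ii) holds by \cite[Corollary 2.3]{GL}, applied to $R^{\rm op}$. Write the members of a finite generating set for $Q$ as $q_i^{-1}p_i$, where $p_i$ and $q_i$ are polynomials in $y$ and $q_i$ is monic. Let $F$ be the smallest stable subalgebra of $D$ containing all their coefficients. Embed $Q$ in the division ring of skew Laurent series $\sum_{j\leq n}a_jy^j$ over $D$, in which
\[
y^{-1}a=\sum_{j\geq0}(-1)^j\delta^j(a)y^{-j-1}\quad\text{or}\quad y^{-1}a=\tau^{-1}(a)y^{-1}.
\]
As $F$ is stable, the series with coefficients in $F$ form a subalgebra. Each $q_i$ has the form $(1-s)y^n$, where $s$ has coefficients in $F$ and involves only negative powers of $y$, so this subalgebra contains $q_i^{-1}=y^{-n}\sum_{j\geq0}s^j$. Hence it contains $Q$ and it follows that $F=D$.
\end{proof}

Part (i) of the next result follows the pattern of Cozzens' examples \cite{Coz}.

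\begin{prop}\label{closed}
Suppose that $(D,\delta)$ or $(D,\tau)$, as appropriate, is linearly closed. Then
\begin{enumerate}
\item every simple left $R$-module is isomorphic to $R/Rc$, and $R/Rc$ is injective;
\item $R$ is simple;
\item the centre of $Q$ is contained in the centre of $D$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $M$ be a simple left $R$-module and let $\mathbf m$ be a column whose $n$ entries form a basis of $M$ over $D$. Write $y\mathbf m=C\mathbf m$, where $C\in M_n(D)$. For $x\in D^n$,
\[
y(x\mathbf m)=(\delta(x)+xC)\mathbf m\quad\text{or}\quad y(x\mathbf m)=\tau(x)C\mathbf m.
\]
In the second case $C$ is invertible because $y$ acts bijectively on $M$. Choose $x\neq0$ such that $\delta(x)=-xC$ or $\tau(x)=xC^{-1}$. Then $x\mathbf m$ is a non-zero element of $M$ annihilated by $c$, so $M\simeq R/Rc$.

The case $n=1$ of \eqref{dereq} or \eqref{auteq} shows that $c$ acts surjectively on $R/Rc$. Thus $\Ext^1_R(R/Rc,R/Rc)=0$. By induction on length, $\Ext^1_R(R/I,R/Rc)=0$ for every non-zero left ideal $I$, so $R/Rc$ is injective by Baer's criterion.

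(ii) Let $I=Rp$ be a non-zero ideal, so that $I^2=Ip=Rp^2$. By (i), every left module of finite length is semisimple. Hence the ring $R/I^2$ has no non-zero nilpotent ideal and $I=I^2$. Therefore $p\in Rp^2$ and $1\in Rp$.

(iii) If $z$ is central in $Q$ then $\{r\in R:zr\in R\}$ is a non-zero ideal of $R$, so $z\in R$ by (ii). The centre of $Q$ is thus a subfield of $R$. In the derivation case all units of $R$ belong to $D$. In the automorphism case they have the form $ay^n$ with $a\in D$, and $z\in D$ because $z$ and $1+z$ are both of this form.
\end{proof}

\section{Derivations}\label{derivations}
In this section and the next, $k$ is countable unless we say otherwise. We shall construct $D$ as the union of a chain of division algebras, with $\delta$ mapping each member of the chain to a later one. The following lemma shows that a derivation can be given arbitrary values on independent elements, and that any one independent element left over can be passed on to the next stage.

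\begin{lemma}\label{extend}
Let $A\subseteq W$ be countable division algebras and let $\delta:A\rightarrow W$ be a derivation. Let $l_1,\ldots,l_n,l\in W$ be independent over $A$ and let $e_1,\ldots,e_n\in W$. There exist a countable division algebra $W'\supseteq W$ and a derivation $\delta':W\rightarrow W'$ extending $\delta$ such that $\delta'(l_i)=e_i$ for $1\leq i\leq n$ and $\delta'(l)$ is independent over $W$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the kernel of the multiplication map $A\otimes_kA\rightarrow A$. By Lemma~\ref{test}, applied to $k\subseteq A$, there is an $A$-bimodule map $\Omega\rightarrow W$ sending $d_k(a)$ to $\delta(a)$. By the exactness of $W\otimes_A-\otimes_AW$, the kernel $L_0$ of the natural map $W\otimes_kW\rightarrow W\otimes_AW$ can be identified with $W\otimes_A\Omega\otimes_AW$. So there is a $W$-bimodule map $L_0\rightarrow W$ sending $d_k(a)$ to $\delta(a)$ for all $a\in A$.

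Let $L$ be the sub-bimodule of $W\otimes_kW$ generated by $L_0$ and the elements $d_k(l_i)$. The images of $d_k(l_1),\ldots,d_k(l_n),d_k(l)$ modulo $L_0$ are free. It follows that the image of $d_k(l)$ modulo $L$ is free and that $L$ is the direct sum of $L_0$ and a free bimodule with basis $d_k(l_1),\ldots,d_k(l_n)$. Hence there is a bimodule map $\psi:L\rightarrow W$ such that
\[
\psi(d_k(a))=\delta(a)\ \text{ for }a\in A\quad\text{and}\quad\psi(d_k(l_i))=e_i\ \text{ for }1\leq i\leq n.
\]
Let
\[
N=\bigl(W\oplus(W\otimes_kW)\bigr)\big/\{(\psi(\omega),-\omega):\omega\in L\},
\]
and let $h$ and $g$ be the images in $N$ of $(1,0)$ and $(0,1\otimes1)$. Then $h\neq0$, $h$ commutes with all elements of $W$ and $N/Wh\simeq(W\otimes_kW)/L$. For $w\in W$, the element $wg-gw$ is the image of $(0,d_k(w))$, which is $\psi(d_k(w))h$ whenever $d_k(w)\in L$.

Let $W'=\U(W,N)$ and define
\[
\delta'(w)=[w,gh^{-1}]=(wg-gw)h^{-1}\quad\text{for }w\in W.
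\]
This is a derivation from $W$ to $W'$ that extends $\delta$ and sends $l_i$ to $e_i$. To deal with $\delta'(l)$, compose the derivation in Lemma~\ref{partial} with the natural projection to obtain a derivation
\[
\partial':W'\rightarrow W'\otimes_W(N/Wh)\otimes_WW'
\]
that vanishes on $W$, on $h$ and hence on $h^{-1}$. If $m$ denotes the image of $lg-gl$ in $N/Wh$ then $\partial'(\delta'(l))=(1\otimes m\otimes1)h^{-1}$. We have seen that $m$ is free. By exactness, so is $1\otimes m\otimes1$, and Lemma~\ref{test} shows that $\delta'(l)$ is independent over $W$.
\end{proof}

\begin{lemma}\label{derstep}
Let $A\subseteq W$ be countable division algebras and let $\delta:A\rightarrow W$ be a derivation. Suppose that $u,v\in A$ are independent over $k$ and that $l\in W$ is independent over $A$. Let $C\in M_n(W)$, $b\in W^n$ and $e\in W$. There exist countable division algebras $W'\supseteq A'\supseteq W$ and a derivation $\delta':A'\rightarrow W'$ extending $\delta$ such that
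\begin{enumerate}
\item $\delta'(x)=xC+b$ for some non-zero row $x$ over $A'$;
\item $\delta'([u,l])=e$;
\item $\delta'([v,l])$ is independent over $A'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{partial}, there is a countable division algebra $A'\supseteq W$ containing elements $x_1,\ldots,x_n$ that are independent over $W$ and, in particular, non-zero. Let $x=(x_1,\ldots,x_n)$. By Lemmas~\ref{double}(i) and \ref{indep}(ii), the elements
\[
x_1,\ldots,x_n,\ [u,l],\ [v,l]
\]
are independent over $A$. Apply Lemma~\ref{extend} to $A\subseteq A'$, assigning to the first $n+1$ of these elements the entries of $xC+b$ and the element $e$.
\end{proof}

\begin{theorem}\label{mainder}
Let $k$ be countable and let $E$ be a countable division algebra over $k$ with a derivation $\delta_E$. There exist a division algebra $D\supseteq E$, a derivation $\delta$ of $D$ extending $\delta_E$ and an element $u\in D$ such that
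\begin{enumerate}
\item $(D,\delta)$ is linearly closed and $D$ is stably generated by $u$;
\item $D[y;\delta]$ is a simple principal ideal domain, generated as a $k$-algebra by $u$ and $y$, with a unique simple left module up to isomorphism;
\item $D(y;\delta)$ has centre $k$ and is generated as a $k$-algebra by $u$, $y$ and $y^{-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{partial}, there is a countable division algebra $A_0\supseteq E$ containing elements $u,v,w$ that are independent over $E$. By Lemma~\ref{indep}(ii), with $n=0$, the elements $u$ and $v$ are independent over $k$. Lemma~\ref{extend} gives a countable division algebra $W_0\supseteq A_0$ and a derivation $\delta_0:A_0\rightarrow W_0$ extending $\delta_E$ such that $\delta_0(u)=v$, $\delta_0(v)=w$ and $l_0:=\delta_0(w)$ is independent over $A_0$.

We now apply Lemma~\ref{derstep} repeatedly. At step $i$ we choose a triple $(C_i,b_i,e_i)$ over $W_i$ and obtain countable division algebras $W_{i+1}\supseteq A_{i+1}\supseteq W_i$ and an extension $\delta_{i+1}:A_{i+1}\rightarrow W_{i+1}$ of $\delta_i$ such that the equation $\delta_{i+1}(x)=xC_i+b_i$ has a non-zero solution over $A_{i+1}$, such that $e_i=\delta_{i+1}([u,l_i])$ and such that
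\[
l_{i+1}:=\delta_{i+1}([v,l_i])
\]
is independent over $A_{i+1}$. The triples are chosen as follows. Fix a list $(j_i,m_i)_{i\geq0}$ of all pairs of non-negative integers in which $j_i\leq i$ for all $i$. As soon as $W_j$ has been constructed, enumerate the countably many triples $(C,b,e)$, of all sizes, over $W_j$. At step $i$ use the $m_i$th triple over $W_{j_i}$.

Let $D=\bigcup A_i=\bigcup W_i$ and let $\delta$ be the derivation of $D$ that extends every $\delta_i$. Every triple over $D$ occurs at some step, so $(D,\delta)$ is linearly closed and every element of $D$ is $e_i$ for some $i$. A stable subalgebra containing $u$ contains $v=\delta(u)$ and $l_0=\delta^3(u)$. By induction it contains every $l_i$, and so it contains every $e_i=\delta([u,l_i])$. Thus (i) holds.

A central element of $D$ belongs to some $A_i$ and commutes with $l_i$, so the centre of $D$ is $k$ by Lemma~\ref{double}(ii). Statements (ii) and (iii) now follow from Proposition~\ref{closed} and Theorem~\ref{criterion}.
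\end{proof}

\section{Automorphisms}\label{automorphisms}
The method of Section~\ref{derivations} needs some adjustment here, because an automorphism must send independent elements to independent elements and its values on them cannot be arbitrary. Instead we shall express the target $e$ as the sum of two elements, one from each end of a partial isomorphism. This requires the fact that independent elements always generate the same division algebra, namely a free field. An analytic criterion of a similar kind for generating the free field is given by Mai, Speicher and Yin \cite{MSY}.

We use the following result of Krause and \v{S}\v{t}ov\'{\i}\v{c}ek \cite[Theorem 6.1]{KS}, which builds on work of Schofield \cite{Sch}.

\begin{theorem}\label{ks}
Let $S$ be a hereditary ring and let $S\rightarrow K$ be an epimorphism in the category of rings such that $\Tor_1^S(K,K)=0$. Then $K$ is the universal localization of $S$ at a set of maps between finitely generated projective $S$-modules.
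\end{theorem}

\begin{lemma}\label{types}
Let $\varphi:A\rightarrow B$ be an isomorphism between division subalgebras of a division algebra $W$. If $l_1,\ldots,l_n\in W$ are independent over $A$ and $r_1,\ldots,r_n\in W$ are independent over $B$ then $\varphi$ extends to an isomorphism $A(l_1,\ldots,l_n)\rightarrow B(r_1,\ldots,r_n)$ sending each $l_i$ to $r_i$.
\end{lemma}
\begin{proof}
Let $N$ be the free $A$-bimodule with basis $X_1,\ldots,X_n$, let $S=T_A(N)$ and let $K=A(l_1,\ldots,l_n)$. The homomorphism $S\rightarrow K$ that fixes $A$ and sends $X_i$ to $l_i$ is a ring epimorphism, as its image generates $K$ as a division ring. There is a standard exact sequence
\[
0\rightarrow S\otimes_AN\otimes_AS\rightarrow S\otimes_AS\rightarrow S\rightarrow0
\]
in which $1\otimes X_i\otimes1\mapsto X_i\otimes1-1\otimes X_i$. Its terms are free as left $S$-modules, so applying $K\otimes_S-$ gives a free resolution of the right $S$-module $K$. Hence $\Tor_1^S(K,K)$ is the kernel of the map $(K\otimes_kK)^n\rightarrow K\otimes_AK$ determined by the $d_A(l_i)$. This is zero by Lemma~\ref{indep}(i).

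The fir $S$ is hereditary and its projective modules are free. By Theorem~\ref{ks}, $K$ is obtained from $S$ by universally inverting a set of matrices. These matrices become invertible over a division ring, so they are square and full. Therefore the inclusion of $S$ in $\U(A,N)$ factors through a homomorphism $K\rightarrow\U(A,N)$. This is injective because $K$ is a division ring and surjective because $S$ generates $\U(A,N)$ as a division ring.

In the same way $B(r_1,\ldots,r_n)\simeq\U(B,N')$, where $N'$ is a free $B$-bimodule whose basis corresponds to $r_1,\ldots,r_n$. Finally $\varphi$ extends to an isomorphism $T_A(N)\rightarrow T_B(N')$ matching the two bases, and hence to an isomorphism $\U(A,N)\rightarrow\U(B,N')$.
\end{proof}

The next lemma takes the place of Lemma~\ref{extend}.

\begin{lemma}\label{hnn}
Let $\varphi:A\rightarrow B$ be an isomorphism between division subalgebras of a countable division algebra $W$. Let $l\in W$ be independent over $A$ and let $r\in W$ be independent over $B$. There exist a countable division algebra $W'\supseteq W$ and a non-zero element $t\in W'$ such that $tat^{-1}=\varphi(a)$ for all $a\in A$, $tlt^{-1}$ is independent over $W$ and $r$ is independent over $tWt^{-1}$.
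\end{lemma}
\begin{proof}
Let $N=W_\varphi\otimes_AW$, where $W_\varphi$ denotes $W$ with $A$ acting on the right through $\varphi$. Let $W'=\U(W,N)$ and let $t=1\otimes1\in N$. Then $t\neq0$ and $ta=\varphi(a)t$ for all $a\in A$. The derivation $\partial$ of Lemma~\ref{partial} takes values in $M:=W'_\varphi\otimes_AW'$, and $\theta:=\partial(t)$ is the element $1\otimes1$ of $M$. As $\partial(W)=0$,
\[
\partial(tlt^{-1})=(\theta l-tlt^{-1}\theta)t^{-1}\quad\text{and}\quad
\partial(t^{-1}rt)=t^{-1}(r\theta-\theta t^{-1}rt).
\]
The relations $ta=\varphi(a)t$ show that there are $W'$-bimodule isomorphisms
\begin{align*}
M&\rightarrow W'\otimes_AW', & p\otimes q&\mapsto pt\otimes q,\\
M&\rightarrow W'\otimes_BW', & p\otimes q&\mapsto p\otimes tq.
\end{align*}
The first sends $\partial(tlt^{-1})$ to $-t\,d_A(l)\,t^{-1}$ and the second sends $\partial(t^{-1}rt)$ to $t^{-1}d_B(r)\,t$. Each of these images is free by Lemma~\ref{indep}(i). By Lemma~\ref{test}, each of $tlt^{-1}$ and $t^{-1}rt$ is independent over $W$. Conjugating the latter by $t$, we see that $r$ is independent over $tWt^{-1}$.
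\end{proof}

\begin{defn}
Fix elements $u$ and $v$, of some division algebra, that are independent over $k$. By a \emph{stage} we mean a tuple $(W,A,B,\varphi,l,r)$ in which $W$ is a countable division algebra, $\varphi:A\rightarrow B$ is an isomorphism between division subalgebras of $W$ that both contain $u$ and $v$, the element $l\in W$ is independent over $A$ and the element $r\in W$ is independent over $B$. A stage $(W',A',B',\varphi',l',r')$ \emph{extends} this one if $W'\supseteq W$ and $\varphi'$ extends $\varphi$. The \emph{reverse} of $(W,A,B,\varphi,l,r)$ is the stage $(W,B,A,\varphi^{-1},r,l)$.
\end{defn}

\begin{lemma}\label{autstep}
Let $(W,A,B,\varphi,l,r)$ be a stage, let $C\in GL_n(W)$, let $b\in W^n$ and let $e\in B$. The stage has an extension $(W',A',B',\varphi',l',r')$, with $A'\supseteq W$, such that
\begin{enumerate}
\item $\varphi'(x)=xC+b$ for some non-zero row $x$ over $A'$;
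\item $e=\varphi'([u,l])+[u,r]$;
\item $l'=\varphi'([v,l])$ and $r'=[v,r]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{partial}, there is a countable division algebra $A'\supseteq W$ containing elements $x_1,\ldots,x_n$ that are independent over $W$. Let $x=(x_1,\ldots,x_n)$ and let $x'=xC+b$. Then $d_W(x')=d_W(x)C$. Right multiplication by an invertible matrix takes a basis of a free bimodule to another basis, so the entries of $x'$ are also independent over $W$. As $d_B(e)=0$, Lemmas~\ref{double}(i) and \ref{indep}(ii) show that
\[
x_1,\ldots,x_n,\ [u,l],\ [v,l]\qquad\text{and}\qquad x'_1,\ldots,x'_n,\ e-[u,r],\ [v,r]
\]
are independent over $A$ and over $B$ respectively. Let
\[
A_1=A(x_1,\ldots,x_n,[u,l])\quad\text{and}\quad B_1=B(x'_1,\ldots,x'_n,e-[u,r]).
\]
By Lemma~\ref{types}, $\varphi$ extends to an isomorphism $\varphi_1:A_1\rightarrow B_1$ such that $\varphi_1(x)=x'$ and $\varphi_1([u,l])=e-[u,r]$. By Lemma~\ref{indep}(iii), $[v,l]$ is independent over $A_1$ and $[v,r]$ is independent over $B_1$. Apply Lemma~\ref{hnn} to $\varphi_1$ and these two elements of $A'$, obtaining $W'\supseteq A'$ and $t\in W'$. It remains to take $B'=tA't^{-1}$ and $\varphi'(a)=tat^{-1}$ for $a\in A'$, and to define $l'$ and $r'$ by (iii).
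\end{proof}

\begin{theorem}\label{mainaut}
Let $k$ be countable and let $E$ be a countable division algebra over $k$ with an automorphism $\tau_E$. There exist a division algebra $D\supseteq E$, an automorphism $\tau$ of $D$ extending $\tau_E$ and an element $u\in D$ such that
\begin{enumerate}
\item $(D,\tau)$ is linearly closed and $D$ is stably generated by $u$;
\item $D[y^{\pm1};\tau]$ is a simple principal ideal domain, generated as a $k$-algebra by $u$, $y$ and $y^{-1}$, with a unique simple left module up to isomorphism;
\item $D(y;\tau)$ has centre $k$ and is generated as a $k$-algebra by $u$, $y$ and $(y^2-y)^{-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $W_0\supseteq E$ be a countable division algebra containing elements $r_0,u,v,l_0$ that are independent over $E$. Let $A_0=E(r_0,u,v)$ and $B_0=E(u,v,l_0)$. By Lemma~\ref{types}, $\tau_E$ extends to an isomorphism $\varphi_0:A_0\rightarrow B_0$ under which $r_0\mapsto u\mapsto v\mapsto l_0$. By Lemma~\ref{indep}, $u$ and $v$ are independent over $k$ and $(W_0,A_0,B_0,\varphi_0,l_0,r_0)$ is a stage.

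Suppose that the $i$th stage $(W_i,A_i,B_i,\varphi_i,l_i,r_i)$ has been constructed. Choose a triple $(C_i,b_i,e_i)$ over $W_i$, with $C_i$ invertible, by the procedure in the proof of Theorem~\ref{mainder}. Apply Lemma~\ref{autstep} to the reverse of the $i$th stage, with $n=1$, $C=1$ and $b=e=0$, and reverse the result. This gives an extension $(W,A,B,\varphi,l,r)$ of the $i$th stage in which
\[
B\supseteq W_i,\qquad l=[v,l_i],\qquad r=\varphi^{-1}([v,r_i]).
\]
As $e_i\in B$, we can now apply Lemma~\ref{autstep} with the triple $(C_i,b_i,e_i)$ to obtain the $(i+1)$th stage. Note that $W_i\subseteq A_{i+1}\cap B_{i+1}$.

Let $D=\bigcup W_i=\bigcup A_i=\bigcup B_i$. The isomorphisms $\varphi_i$ have a common extension to an automorphism $\tau$ of $D$. Every triple over $D$, with an invertible matrix, is used at some step. Hence $(D,\tau)$ is linearly closed and every element of $D$ is $e_i$ for some $i$. Let $F$ be a stable subalgebra containing $u$. Then $F$ contains $r_0$, $v$ and $l_0$. If $F$ contains $l_i$ and $r_i$ then it contains the elements $l$ and $r$ displayed above, and hence it contains
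\[
l_{i+1}=\tau([v,l]),\qquad r_{i+1}=[v,r]\qquad\text{and}\qquad e_i=\tau([u,l])+[u,r].
\]
Thus $F=D$ and (i) holds.

As before, Lemma~\ref{double}(ii) shows that the centre of $D$ is $k$. The algebra generated by $y$ and $(y^2-y)^{-1}$ contains $y^{-1}$ and $(y-1)^{-1}$, so (ii) and (iii) follow from Proposition~\ref{closed} and Theorem~\ref{criterion}.
\end{proof}

We can now answer the question from \cite{GL} over every field.

\begin{cor}\label{answer}
For an arbitrary field $k$, the following are equivalent:
\begin{enumerate}
\item $k$ is countable;
\item some division algebra of the form $D(y;\delta)$ is affine over $k$;
\item some division algebra of the form $D(y;\tau)$ is affine over $k$;
\item some division algebra of the form $D(y;\tau,\delta)$ is affine over $k$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorems~\ref{mainder} and \ref{mainaut}, with $E=k$, (i) implies (ii) and (iii), and each of these implies (iv). That (iv) implies (i) is Amitsur's argument \cite{Am}: an affine algebra has countable dimension, whereas the elements $(y-\lambda)^{-1}$, $\lambda\in k$, are linearly independent over $k$.
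\end{proof}

\section{Examples}\label{examples}

\begin{example}[{\bf The two conditions of the criterion}]
Neither condition in Theorem~\ref{criterion} implies the other. For $D=k$, the first holds and the second fails. For the opposite behaviour, let $k=\F_p$, let $D$ be its algebraic closure and let $\tau$ be the Frobenius automorphism. Then $D[y^{\pm1};\tau]$ has a single simple module \cite{Coz,Os}, but every finite subset of $D$ lies in a finite, and hence stable, subfield. Thus $D(y;\tau)$ is not affine, as was shown in \cite[Example 2.6]{GL}.
\end{example}

\begin{example}[{\bf Affine $V$-domains}]
A \emph{left $V$-domain} is a domain whose simple left modules are all injective. By Proposition~\ref{closed}, the ring $R=D[y;\delta]$ of Theorem~\ref{mainder} is a left $V$-domain that is generated by two elements as a $k$-algebra and is not a division ring. When $k=\F_p$, it is generated by two elements as a ring.

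Here the quotient ring $Q$ is even generated by $y^{-1}$ as an $R$-bimodule. To see this, let $0\neq p\in R$. As $R/Rp$ is a direct sum of copies of $R/Ry$, there are elements $a_i,r_i,s_i,t$ of $R$ such that $ya_i=r_ip$ and $\sum s_ia_i+tp=1$. Then $p^{-1}=\sum s_iy^{-1}r_i+t$, and $t=(ty)y^{-1}$. The same argument applies to the ring in Theorem~\ref{mainaut}, with $y-1$ in place of $y$.
\end{example}

\begin{example}[{\bf Several indeterminates}]
Theorem~\ref{mainaut} has no analogue for several commuting automorphisms. Let $k$ be any field, let $\tau_1,\ldots,\tau_n$ be commuting automorphisms of any division algebra $D$, where $n\geq2$, and let $Q$ be the quotient division ring of the skew Laurent polynomial ring
\[
T=D[y_1^{\pm1},\ldots,y_n^{\pm1};\tau_1,\ldots,\tau_n].
\]
We show that $Q$ is not affine. Suppose that it is. Taking a common denominator, we see that $Q$ is generated by $T$ and $q^{-1}$ for some non-zero $q\in T$. Choose $\omega\in\Z^n$ such that the integers $\omega\cdot\nu$ are distinct as $\nu$ runs through the exponents of the monomials $y^\nu$ that occur in $q$. Grade $T$ by giving $Dy^\nu$ degree $\omega\cdot\nu$, let $\deg$ denote the highest degree of a non-zero component, with $\deg0=-\infty$, and extend $\deg$ to $Q$ by setting $\deg(ab^{-1})=\deg a-\deg b$.

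Let $S$ be the set of those $z\in Q$ such that, for every $m\geq0$, there exists $r\in T$ with $\deg(z-r)<-m$. This is a subalgebra of $Q$ containing $T$. By the choice of $\omega$, we can write $q=a(1-s)$, where $a$ is a unit of $T$, $s\in T$ and $\deg s<0$. The elements $(1+s+\cdots+s^j)a^{-1}$ show that $q^{-1}\in S$, whence $S=Q$.

As $n\geq2$, there is a non-zero $\nu\in\Z^n$ with $\omega\cdot\nu=0$. The element $f=1-y^\nu$ is homogeneous of degree $0$. Since $f^{-1}\in S$, there exists $r\in T$ such that $\deg(1-fr)<0$, and the component $r_0$ of $r$ in degree $0$ satisfies $fr_0=1$. This is impossible because every unit of $T$ has a single term.
\end{example}

\end{document}
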